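# Algebraic relations among function field gamma values at algebraic arguments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wei determined all algebraic relations among the values of the arithmetic, geometric and two-variable gamma functions of $\mathbb F_q[\theta]$ at rational arguments. We allow the geometric argument $x$ to be any algebraic number, and at irrational $x$ we include all derivatives in $x$. All algebraic relations still come from the functional equations. In particular, Thakur's gamma function is transcendental at every irrational algebraic point. The main tool is an algebraic independence theorem for nonlinear Mahler systems.

## 1. Introduction

Let $A=\mathbb F_q[\theta]$, of characteristic $p$. Let $A_+$ be the set of monic polynomials and $k=\mathbb F_q(\theta)$. Let $\mathbf C$ be the completed algebraic closure of $\mathbb F_q((1/\theta))$, with $|\theta|=q$, and let $\bar k$ be the algebraic closure of $k$ in $\mathbf C$.

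For $y\in\mathbb Z_p$ write $y-1=\sum m_iq^i$ with $0\le m_i<q$. Put $d_i=\prod_{0\le j<i}(1-\theta^{q^j-q^i})$. The three gamma functions of Goss and Thakur are, in the normalization of [W],
$$\Gamma_{\rm ari}(y)=\prod_i d_i^{m_i},\qquad \Gamma_{\rm geo}(x)=\frac1x\prod_{a\in A_+}\Big(1+\frac xa\Big)^{-1},$$
$$\Gamma(x,y)=\frac1{x\,\Gamma_{\rm ari}(y)}\prod_{a\in A_+}\Big(1+\frac xa\Big)^{-m_{\deg a}}.$$
Arguments $x\in -A_+\cup\{0\}$ of these functions are always excluded. The Hasse derivatives in $x$ are defined by $f(x+\delta)=\sum_j\partial^jf(x)\delta^j$. Let $\tilde\pi$ be the Carlitz period and $\exp_C$ the Carlitz exponential, and put
$$E(x)=\exp_C(\tilde\pi x)=\tilde\pi x\prod_{0\ne a\in A}(1-x/a).$$

### 1.1. Known results

The strongest result at rational arguments is due to Wei [W]. For $\mathfrak n\in A_+$ and $\ell\ge1$, the values of the three functions at $x\in\frac1{\mathfrak n}A$ and $y\in\frac1{q^\ell-1}\mathbb Z$ generate a field whose transcendence degree over $\bar k$ is
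$$t(\mathfrak n,\ell)=1+\Big(\ell-\frac1{(q-1)^{\epsilon_{\mathfrak n}}}\Big)\#(A/\mathfrak n)^\times. \tag{1}$$
Here $\epsilon_{\mathfrak n}=1$ if $\deg \mathfrak n>0$, and $\epsilon_{\mathfrak n}=0$ otherwise. Hence all relations among these values follow from the functional equations. This contains the theorems of Anderson–Brownawell–Papanikolas [ABP] on $\Gamma_{\rm geo}$ and of Chang–Papanikolas–Thakur–Yu [CPTY] on $\Gamma_{\rm ari}$.

Other work adds zeta values [CPY], treats $v$-adic arithmetic gamma values [CWY], or treats hyperderivatives attached to $\Gamma_{\rm ari}$ [HM, Ha]. None of it covers irrational $x$, and [Ha] leaves the derivatives of $\Gamma_{\rm geo}$ open.

For $x\in\bar k\setminus k$, the product $\prod_{\epsilon\in\mathbb F_q^\times}\Gamma_{\rm geo}(\epsilon x)$ is an algebraic multiple of $\tilde\pi/E(x)$. The number $E(x)$ is transcendental by Wade's analogue of the Gelfond–Schneider theorem [Wa]. Results of small transcendence degree for $\exp_C$ are in [BBT, D1]. For $q>2$, I know of no earlier transcendence result for an individual value $\Gamma_{\rm geo}(x)$ with $x\in\bar k\setminus k$.

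### 1.2. The functional equations

Fix $\ell\ge1$. For $c\in\mathbb Z/\ell$, represented by $0\le c<\ell$, put
$$G_c(x)=\prod_{a\in A_+,\ \deg a\equiv c\ (\ell)}(1+x/a),\qquad y_c=1+\frac{q^c}{1-q^\ell}.$$
Then
$$\Gamma(x,y_c)=\big(\Gamma_{\rm ari}(y_c)\,x\,G_c(x)\big)^{-1}. \tag{2}$$

Write $f\doteq g$ if $f/g\in k(x)^\times$ has all its finite zeros and poles in $k$. The standard functional equations (see [G, T]) take the following form.

* **(D)** For $y\in\frac1{q^\ell-1}\mathbb Z$ we have $\Gamma_{\rm ari}(y)\Gamma(x,y)\doteq\prod_cG_c(x)^{-n_c}$, where $n_c$ is the eventual value of the digits $m_i$ with $i\equiv c$. Also $\Gamma_{\rm geo}\doteq\prod_cG_c^{-1}$.
* **(T)** $G_c(x+a)\doteq G_c(x)$ for $a\in A$.
* **(M)** $G_{c+\deg\mathfrak m}(x)\doteq\prod_{\deg a<\deg \mathfrak m}G_c\big(\frac{x+a}{\mathfrak m}\big)\big/G_c\big(\frac a{\mathfrak m}\big)$ for $\mathfrak m\in A_+$.
* **(R)** $\tilde\pi x\prod_{\epsilon\in\mathbb F_q^\times}\prod_cG_c(\epsilon x)=E(x)$.
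* **(C)** $E$ is $\mathbb F_q$-linear with kernel $A$, and $E(\theta x)=\theta E(x)+E(x)^q$. Its Taylor coefficients at $0$ lie in $k[\tilde\pi]$.

Put $U_c=\prod_{i\ge0,\ i\equiv c\ (\ell)}(1-\theta^{1-q^{i+1}})$. Since $d_{i+1}=d_i^q(1-\theta^{1-q^{i+1}})$, we have, with indices modulo $\ell$,
$$\Gamma_{\rm ari}(y_{c+1})=\Gamma_{\rm ari}(y_c)^q\,U_c,\qquad \tilde\pi\prod_cU_c\in\bar k^\times. \tag{3}$$

### 1.3. New results

Let $\mathcal W$ be the algebraic closure in $\mathbf C$ of the field generated over $k$ by all values and derivatives at rational arguments:
$$\Gamma_{\rm ari}(y),\quad \partial^j\Gamma_{\rm geo}(r),\quad \partial^j\Gamma(r,y)\qquad(r\in k,\ y\in\mathbb Z_{(p)},\ j\ge0).$$
It contains all the values considered by Wei, and it contains $\tilde\pi$.

Call a finite set $X\subset\bar k\setminus k$ *reduced* if the following holds: whenever $x\ne x'$ are in $X$ and $x'\in\rho x+k$ with $\rho\in k$, we have $\rho=1$ and $x'-x\notin A$.

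**Theorem A.** *Let $X$ be reduced and $\ell\ge1$. Let $\xi_1,\dots,\xi_n\in\bar k$ be such that $1,\xi_1,\dots,\xi_n$ are linearly independent over $k$. Then the numbers*
$$E(\xi_1),\dots,E(\xi_n),\qquad \partial^j\Gamma(\epsilon x,y_c),$$
*where $x\in X$, $j\ge0$ and $(\epsilon,c)\in(\mathbb F_q^\times\times\mathbb Z/\ell)\setminus\{(1,0)\}$, are algebraically independent over $\mathcal W$.*

No separability is assumed.

**Theorem A determines all relations.** Take finitely many values and derivatives with $x\in\bar k\setminus k$ and $y\in\mathbb Z_{(p)}$. Choose a common $\ell$ and use (D) to pass to the $G_c$. Group the arguments by the line they span in $\bar k/k$. In each group choose $\xi$ so that every argument has the form $\epsilon\mathfrak m\xi+r$, with $\epsilon\in\mathbb F_q^\times$, $\mathfrak m\in A_+$ and $r\in k$.

Then (M) and (T) reduce to arguments $\epsilon x$ with $x$ in a reduced set. Equation (R) eliminates $(\epsilon,c)=(1,0)$ in favour of $E(x)$. Finally, (C) writes the $E(x)$ as polynomials over $\bar k$ in suitable $E(\xi_i)$.

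So the functional equations express the given numbers as rational functions over $\mathcal W$ of a family as in Theorem A. A relation over $\mathcal W$ holds if and only if this substitution turns it into an identity.

**Corollary 1.** *Let $\xi_1,\dots,\xi_n$ be as in Theorem A. The values of the three gamma functions at*
$$x\in\tfrac1{\mathfrak n}A+\mathbb F_q\xi_1+\dots+\mathbb F_q\xi_n,\qquad y\in\tfrac1{q^\ell-1}\mathbb Z$$
*generate a field whose transcendence degree over $\bar k$ is*
$$t(\mathfrak n,\ell)+n+\Big(\ell-\frac1{q-1}\Big)(q^n-1)\,\#(A/\mathfrak n).$$

The case $n=0$ is Wei's theorem.

*Proof.* Let $X$ consist of the elements $\xi+a/\mathfrak n$, where $\deg a<\deg\mathfrak n$ and $\xi$ runs through one generator of each $\mathbb F_q$-line in $\sum\mathbb F_q\xi_i$. This set is reduced and has $\#(A/\mathfrak n)(q^n-1)/(q-1)$ elements.

By (D), (T), (R) and (C), our field is generated over Wei's field by the $E(\xi_i)$ and the $((q-1)\ell-1)\#X$ numbers $\Gamma(\epsilon x,y_c)$ of Theorem A. Now use Theorem A and (1). ∎

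**Corollary 2.**

1. *For $x\in\bar k\setminus k$ and $y\in\mathbb Z_{(p)}\setminus\mathbb Z_{>0}$, the numbers $\Gamma_{\rm geo}(x)$ and $\Gamma(x,y)$ are transcendental, even over $\mathcal W$.*
2. *If $q>2$ and $X$ is reduced, then the numbers $\partial^j\Gamma_{\rm geo}(x)$, for $x\in X$ and $j\ge0$, are algebraically independent over $\mathcal W$.*
3. *For $\xi_i$ as in Theorem A, the numbers $\tilde\pi,\exp_C(\tilde\pi\xi_1),\dots,\exp_C(\tilde\pi\xi_n)$ are algebraically independent over $\bar k$.*

*Proof.* For the first part take $X=\{x\}$ and $\xi_1=x$. By (R), all the $G_c(\epsilon x)$ are algebraically independent over $\mathcal W$. In (D), the $n_c$ are not all zero.

For the second part take $\ell=1$, fix $\epsilon\neq1$, and apply Theorem A to $\epsilon^{-1}X$. For the third, note that $\tilde\pi\in\mathcal W$ is transcendental over $\bar k$. ∎

The third part is the Carlitz analogue of Schanuel's conjecture for algebraic multiples of the period.

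Two questions are not treated here: irrational $y\in\mathbb Z_p$, and the relations inside $\mathcal W$ among derivatives at rational points.

### 1.4. Method

We do not use $t$-motives, and Theorem A does not depend on (1). The partial products of the gamma functions form an orbit of a nonlinear rational map. Section 2 reduces the algebraic independence of their limits to that of certain power series. Sections 3–5 prove the independence of those series.

The use of Mahler's method for Carlitz periods and logarithms is due to Denis [D2]. Theorem B below is modelled on Nishioka's theorem for linear systems [N], proved in characteristic $p$ by Fernandes [F]. Its first step is a Mahler-type auxiliary construction; compare [AF].

The stabilizer count in Section 4 follows a pattern familiar from Manin–Mumford and Ax–Lindemann theorems; see [BNS] for Drinfeld modules. Section 5 combines a Kolchin–Ostrowski argument with a comparison of poles, as in Hölder's theorem.

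## 2. A theorem on nonlinear Mahler systems

Let $\mathbb F=\overline{\mathbb F}_q\subset\mathbf C$. The other notation in this section is local to it.

Let $Q\ge2$ be an integer, and let $v$ and $w=(w^1,\dots,w^m)$ be variables. Let $\Delta\in\mathbb F[v,w]$ satisfy $\Delta(0,w)=1$. Consider a map
$$T(v,w)=(v^Q,\Theta(v,w)),\qquad \Theta=w+vR,\qquad R\in\mathbb F[v,w,1/\Delta]^m. \tag{4}$$
It fixes the hyperplane $v=0$ pointwise. Let $P_N=(v_N,w_N)\in\mathbf C^{m+1}$, for $N\ge0$, be an orbit of $T$ with
$$\Delta(P_N)\ne0,\qquad 0<|v_0|<1,\qquad w_N\to\omega\in\mathbf C^m.$$

We will use the identity
$$\Theta(v,w)-\Theta(v,w')=(1+vM)(w-w'), \tag{5}$$
where $M$ is a matrix over $\mathbb F[v,w,w',1/\Delta(v,w),1/\Delta(v,w')]$.

**Lemma 2.1.** *There is a unique $\Psi\in\mathbb F[w][[v]]^m$ with $\Psi(0,w)=w$ and*
$$\Psi(v^Q,w)=\Theta(v,\Psi(v,w)).$$
*For some constant $c$, its coefficient of $v^j$ has degree at most $1+cj$. The series $f(v)=\Psi(v,\omega)$ converges near $0$, and $f(v_N)=w_N$ for all large $N$.*

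*Proof.* The equation reads $\Psi(v,w)=\Psi(v^Q,w)-vR(v,\Psi(v,w))$. This determines the coefficients recursively.

Give each $w^i$ weight $1$ and give $v$ weight $-c$. For large $c$, all monomials in the expansion of $vR$ have weight at most $0$. By induction, all monomials of $\Psi$ have weight at most $1$. This gives the degree bound and the convergence.

For large $N$, the sequences $w_N$ and $f(v_N)$ satisfy the same recurrence. By (5), the norm of their difference is eventually constant. Both tend to $\omega$, so this constant is $0$. ∎

Let $K\subset\mathbf C$ be a finite extension of $\mathbb F(\theta)$. For $z\in K$ let $h(z)$ be the degree of the polar divisor of $z$. The product formula gives Liouville's inequality: $\log|z|\ge-C_K\,h(z)$ for $z\neq0$.

**Theorem B.** *Suppose that all $P_N$ lie in $K^{m+1}$, and that their coordinates have height $O(N^aQ^N)$ for some integer $a\ge 0$. Then*
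$$\operatorname{trdeg}_{\mathbb F}\mathbb F(\omega)=\operatorname{trdeg}_{\mathbb F(v)}\mathbb F(v,f(v)).$$

In the proof, a *variety* is an irreducible closed subvariety of $\mathbb A^{m+1}$ over $\mathbb F$. We use four standard facts.

* **(F1)** The degrees of the components of $W\cap W'$ sum to at most $\deg W\deg W'$. A variety $W$ is the common zero set of polynomials of degree at most $\deg W$. See [He].
* **(F2)** If $P_i\in W$, let $T_*W$ be the closure of $T(W\setminus\{\Delta=0\})$. It is a variety containing $P_{i+1}$, of dimension at most $\dim W$ and degree at most $C_0\deg W$. Here $C_0\geq 1$ depends only on $T$. This follows by applying (F1) to the graph of $T$ and projecting.
* **(F3)** Let $\nu$ be the order of vanishing along a prime divisor of the normalization of $W$. If a polynomial $G$ is not identically zero on $W$, then $\nu(G)\le\deg G\cdot\deg W$. This is Bézout's theorem.
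* **(F4)** Let $S\ge3$. If polynomials $f_i$ of degree at most $S$ have no common zero in $\mathbb A^{m+1}$, then $1=\sum g_if_i$ with $\deg g_i\le S^{m+1}$. This is Kollár's effective Nullstellensatz [K].

*Proof of Theorem B.* Call the left side $t$ and the right side $d$. Let $Z$ be the variety of the prime ideal $\{G\in\mathbb F[v,w]:G(v,f(v))=0\}$. It has dimension $d+1$ and contains $P_N$ for large $N$. The point $(0,\omega)$ lies on the proper closed subset $Z\cap\{v=0\}$, so $t\le d$.

Suppose that $t\le d-1$. We will find a variety of dimension at most $d$ that contains a whole tail of the orbit, and this will be a contradiction.

**Step 1. For large $N$, the point $P_N$ lies on a variety of dimension at most $d$ and degree $N^{O(1)}$.**

Choose $d+1$ coordinates that are algebraically independent on $Z$. The polynomials $G$ over $\mathbb F$ of degree at most $D$ in these coordinates form a space of dimension $\gg D^{d+1}$. By Lemma 2.1,
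$$G(v,f(v))=\sum_ja_j(\omega)v^j,\qquad a_j\in\mathbb F[w],\quad \deg a_j\le D+cj.$$

Let $D'\ge D$. For $j<D'$, the numbers $a_j(\omega)$ lie in a fixed $\mathbb F$-space of dimension $O(D'^{\,t})$. Their vanishing therefore amounts to $O(D'^{\,t+1})=O(D'^{\,d})$ linear conditions on $G$. So for large $D$ there is $G\ne0$ such that $G(v,f(v))$ vanishes to order at least $D'$, with $D'\gg D^{1+1/d}$.

Put $\rho=\max(1,\|\omega\|)$. For $N$ beyond a bound independent of $D$,
$$|G(P_N)|\le(\rho^{c+1}|v_N|)^{D'}\le|v_0|^{D'Q^N/2}.$$
On the other hand, $h(G(P_N))=O(DN^aQ^N)$. Take $D=N^{(a+1)d}$, so that $D'\gg DN^{a+1}$. For large $N$, Liouville's inequality forces $G(P_N)=0$. A component of $Z\cap\{G=0\}$ through $P_N$ is the required variety.

**Step 2. Long chains of varieties of small degree.**

For $S\ge3$, an *$(r,S)$-run* is a finite interval of indices $i$, together with varieties $W_i\ni P_i$ of dimension at most $r$ and degree at most $S$. Call $r$ *good* if the ratio $(\text{length})/\log S$ is unbounded over all $S$ and all $(r,S)$-runs.

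Step 1, applied to the intervals $[N,2N]$, shows that $d$ is good. The number $0$ is not good, because $v_i\notin\mathbb F$. Let $r$ be the least good number, so $1\le r\le d$.

Fix a constant $B$, to be chosen in Steps 3 and 4. We claim that there are $S\ge3$, an index $N\ge n:=\lceil B\log S\rceil$, and varieties $W_i\ni P_i$ for $N\le i\le N+n$, such that
$$\dim W_i=r,\qquad \deg W_i\le S,\qquad W_{i+1}=T_*W_i\quad(i<N+n). \tag{6}$$

In an $(r,S)$-run, call a non-initial index $i$ a *break* if $\dim W_i<r$ or $T_*W_{i-1}\ne W_i$. At a break, $P_i$ lies on a variety of dimension at most $r-1$ and degree at most $C_0S^2$. Indeed, take either $W_i$ or a component of $W_i\cap T_*W_{i-1}$. By (F2), $P_{i+j}$ then lies on a variety of dimension at most $r-1$ and degree at most $C_0^{j+1}S^2$.

Suppose every $2n+1$ consecutive non-initial indices of the run include a break. Deleting the first $2n+1$ indices then leaves an $(r-1,C_0^{2n+1}S^2)$-run. As $r-1$ is not good, the original run has length $O_B(\log S)$.

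Since $r$ is good, some run is longer than this. That run has $2n+1$ consecutive indices that are not breaks. The last $n+1$ of them give (6).

**Step 3. If $B$ is large, then $W_N$ meets the hyperplane $v=0$.**

Otherwise (F1) and (F4) give a polynomial $g$ over $\mathbb F$, of degree at most $S^{m+1}$, with $vg=1$ on $W_N$. Let $\rho_1\ge1$ bound the coordinates of the whole orbit. Evaluating at $P_N$ gives
$$1\le|v_0|^{Q^N}\rho_1^{S^{m+1}}.$$
Since $Q^N\ge S^{B\log Q}$ and $S\ge3$, this fails when $B$ is large. The required size of $B$ does not depend on $S$.

**Step 4. If $B$ is large, then $W_{N+1}=W_N$.**

By Step 3, the normalization of $W_N$ has a prime divisor with $\nu(v)>0$. Let $Y\subset W_N\cap\{v=0\}$ be its image, which has dimension $r-1$. Let $O$ be the completed valuation ring of $\nu$, with maximal ideal $\mathfrak p$. For the generic point $(v,w)$ of $W_N$, write $T^j(v,w)=(v^{Q^j},w^{(j)})$. Then $w^{(j)}\in O^m$.

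The map $T^n$ embeds the function field of $W_{N+n}$ in that of $W_N$. Since $T^n$ is the identity on $Y$, the restriction of $\nu$ has centre $Y$ on $W_{N+n}$, and this centre has codimension one. Hence the restriction is $e\nu'$, where $e\geq1$ and $\nu'$ is the order along a prime divisor of the normalization of $W_{N+n}$. Applying (F3) to the first coordinate on $W_{N+n}$ gives $Q^n\nu(v)\le eS$. Thus
$$e\ge Q^n/S.$$

The completed valuation ring $O'\subset O$ of $\nu'$ has a coefficient field $\kappa\supset\mathbb F$. Its maximal ideal lies in $\mathfrak p^e$ and contains $v^{Q^n}$. So there is $\eta\in\kappa^m$ with
$$w^{(n)}\equiv\eta\equiv\Psi(v^{Q^n},\eta)\pmod{\mathfrak p^e}.$$
By (5) and descending induction,
$$w^{(j)}\equiv\Psi(v^{Q^j},\eta)\pmod{\mathfrak p^e}\qquad(0\le j\le n). \tag{7}$$

Let $G$ be a polynomial of degree at most $S$ that vanishes on $W_{N+1}$. Put $g(v)=G(v,\Psi(v,\eta))\in\kappa[[v]]$. The case $j=1$ of (7) gives $\nu(g(v^Q))\ge e$. Since $\nu$ is trivial on $\kappa$, it follows that $\nu(g(v))\ge e/Q$. The case $j=0$ now gives
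$$\nu(G(v,w))\ge e/Q\ge Q^{n-1}/S.$$

For large $B$ the last quantity exceeds $S^2$. By (F3), $G$ then vanishes on $W_N$. By (F1), $W_N\subset W_{N+1}$. The two varieties have the same dimension, so they are equal.

**Conclusion.** We have $T_*W_N=W_N$, so $P_i\in W_N$ for all $i\ge N$. If $G$ vanishes on $W_N$, the convergent series $G(v,f(v))$ has zeros accumulating at $0$, and so it is zero. Hence $Z\subset W_N$. This contradicts $\dim Z=d+1>r$. ∎

## 3. Series interpolating the Carlitz polynomials

Let $A_{<N}$ be the space of polynomials of degree less than $N$. Let $b_N$ be the $\mathbb F_q$-linear polynomial of degree $q^N$ with kernel $A_{<N}$ and $b_N(\theta^N)=1$. Carlitz's identities [G, Ch. 3] are
$$b_N(x)=\frac{x\prod_{0\ne a\in A_{<N}}(1-x/a)}{\prod_{j=1}^N(\theta-\theta^{q^j})},\qquad 1+b_N(x)=\prod_{a\in A_+,\ \deg a=N}\Big(1+\frac xa\Big), \tag{8}$$
$$b_{N+1}(x)=\frac{b_N(x)^q-b_N(x)}{\theta^{q^{N+1}}-\theta},\qquad b_{N+1}(\theta x)=\theta^{q^{N+1}}b_{N+1}(x)+b_N(x). \tag{9}$$

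Write $\tilde\pi=v_0^{-1}\prod_{j\ge1}(1-\theta^{1-q^j})^{-1}$, where $v_0^{q-1}=-\theta^{-q}$. Put
$$v_N=v_0^{q^N},\qquad s=-v^{1-q},\qquad\text{so that } s(v_N)=\theta^{q^{N+1}}.$$

Fix $J\ge1$ and work modulo $\delta^J$. An element of $\mathbf C[\delta]/(\delta^J)$ is regarded as a vector of $J$ coordinates. For $x\in\bar k[\delta]/(\delta^J)$ put $w_N(x)=b_N(x)/v_N$. By (8) and (9),
$$w_N(x)\to E(x),\qquad w_{N+1}=\frac{w_N-v_N^{q-1}w_N^q}{1+\theta v_N^{q-1}}. \tag{10}$$
This recurrence has the form (4) once $\theta$ is added as a constant coordinate.

Let $\mathcal M\subset\mathbf C((v))$ be the field of Laurent series that converge in a punctured neighbourhood of $0$. An element of $\mathcal M$ is determined by its values at infinitely many $v_N$. Put $(\sigma f)(v)=f(v^q)$. The fixed field of every positive power of $\sigma$ is $\mathbf C$.

By Lemma 2.1 there is a convergent series $\beta_x=E(x)v+\cdots$ with
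$$\beta_x(v_N)=b_N(x)\quad\text{for large }N.$$
The map $x\mapsto\beta_x$ is $\mathbb F_q$-linear and vanishes on $A$. By (9),
$$\sigma\beta_x=\frac{\beta_x^q-\beta_x}{s-\theta},\qquad \sigma\beta_{\theta x}=s\,\sigma\beta_x+\beta_x. \tag{11}$$

Let $a\in A$ and $e\ge\max(0,\deg a)$. Iterating (9) gives a polynomial $B_{a,e}\in k(v)[Y]$, nonzero if $a\neq0$, such that
$$b_{N+e}(aZ)=B_{a,e}(v_N;b_N(Z)),\qquad\text{and hence}\qquad \sigma^e\beta_{ax}=B_{a,e}(\beta_x). \tag{12}$$

Fix $L\ge1$. Let $F$ be the smallest subfield of $\mathcal M$ with the following three properties:

* it contains $\mathbf C(v)$;
* it is algebraically closed in $\mathcal M$;
* it contains every $f\in\mathcal M$ that satisfies $\sigma^Lf=af+b$ with $a\in F^\times$ and $b\in F$.

The field $\sigma^{-1}(F)$ has the same three properties, so $\sigma F\subset F$. We will see that $F$ contains all the series attached to rational arguments.

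**Lemma 3.1.** *For $r\in k$, the coordinates of $\beta_{r+\delta}$ lie in $F$. For $z\in\bar k\setminus k$, the series $\beta_z$ is transcendental over $F$.*

*Proof.* Choose $0\ne a\in A$ with $ar\in A$. By (12), $B_{a,e}(\beta_r)=0$, so $\beta_r\in F$.

Write $\beta_\delta=\sum_{j\ge1}f_j\delta^j$. By (11), $(s-\theta)\sigma f_j=f_{j/q}^q-f_j$, where $f_{j/q}=0$ if $q\nmid j$. Iterate this $L$ times. Induction on $j$ then gives $f_j\in F$. This proves the first statement.

Next we show that $\beta_z$ is transcendental over $\mathbf C(v)$. Write $\psi_z=\beta_z/v=\sum_nc_n(z)v^n$. The second equation in (11) says that
$$\psi_z=\sigma\psi_z+v^{q-1}\sigma\psi_{\theta z}.$$
Therefore $c_{qn}(z)=c_n(z)$ and $c_{qn+q-1}(z)=c_n(\theta z)$. In particular $c_{q^i-1}(z)=E(\theta^iz)$.

We use the theorem of Sharif–Woodcock and Harase [SW, Hr]. It says that an algebraic power series over a perfect field of characteristic $p$ lies in a finite-dimensional space stable under the Cartier operators. In particular this space is stable under $\sum c_nv^n\mapsto\sum c_{qn}^{1/q}v^n$.

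If $\psi_z$ were algebraic, the series $\sum_nc_n(z)^{1/q^j}v^n$, for $j\ge0$, would thus be linearly dependent over $\mathbf C$. All the $c_n(z)$ would then be roots of one nonzero polynomial. So $E(\theta^iz)=E(\theta^{i'}z)$ for some $i\ne i'$. This gives $z\in k$, a contradiction.

It remains to show that $\beta=\beta_z$ is not in $F$. Every element of $F$ lies in a finite tower $F_0\subset F_1\subset\cdots$ of the following kind. The field $F_0$ is the algebraic closure of $\mathbf C(v)$ in $\mathcal M$. The field $F_{i+1}$ is the algebraic closure in $\mathcal M$ of some $F_i(f)$, where $\sigma^Lf\in F_i^\times f+F_i$. Each $F_i$ is $\sigma^L$-stable.

We know that $\beta\notin F_0$. Suppose that $\beta\in F_{i+1}\setminus F_i$. Then $f$ and $\beta$ are both transcendental over $F_i$, and they satisfy a nonzero relation $R(f,\beta)=0$ over $F_i$.

Applying $\sigma^{Lj}$ gives a relation of the same degree between $f$ and $\sigma^{Lj}\beta$. By (11), $\sigma^{Lj}\beta$ is a polynomial in $\beta$ of degree $q^{Lj}$ over $\mathbf C(v)$. With $K'=F_i(f,\beta)$ we get
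$$q^{Lj}\le[K':F_i(\sigma^{Lj}\beta)]\le[K':F_i(f)]\cdot\deg R$$
for every $j$. This is impossible. ∎

**Specialization.** Let $Z=(Z_1,\dots,Z_n)$ be variables. For $R\in F[Y_1,\dots,Y_n]$ and large $N$, put
$$R_N(Z)=R\big(v_N;b_N(Z_1),\dots,b_N(Z_n)\big)\in\mathbf C[Z].$$
If $R\ne0$, then $R_N\ne0$ for large $N$. So the notation extends to $F(Y)$, and each identity in $F(Y)$ specializes to an identity for all large $N$.

Extend $\sigma$ to $F(Y)$ by $\sigma Y_i=(Y_i^q-Y_i)/(s-\theta)$. Then
$$(\sigma R)_N=R_{N+1},\qquad R_N(Z+\lambda)=R_N(Z)\quad\text{for }\lambda\in A_{<N}^n. \tag{13}$$

## 4. Independence of the series $\beta_\xi$

**Proposition 4.1.** *If $1,\xi_1,\dots,\xi_n\in\bar k$ are linearly independent over $k$, then $\beta_{\xi_1},\dots,\beta_{\xi_n}$ are algebraically independent over $F$.*

*Proof.* Take a counterexample with $n$ minimal. By Lemma 3.1, $n\ge2$. The ideal of relations is generated by one polynomial $R\in F[Y]$. By (11), $\sigma R$ is also a relation, so $R\mid\sigma R$.

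Choose $N_0$ large. Then for all $N\ge N_0$,
$$R_N\ne0,\qquad R_N(\xi)=0,\qquad R_N\mid R_{N+1},\qquad \deg R_N\le q^N\deg R.$$
Let $V\subset\mathbf C^n$ be an irreducible component of $\{R_{N_0}=0\}$ through $\xi=(\xi_1,\dots,\xi_n)$. We will show that $V$ is a translate of a $k$-rational hyperplane.

*The stabilizer of $V$ is large.* Put
$$\Lambda=\{\lambda\in A^n:V+\lambda=V\},\qquad \Lambda_N=\Lambda\cap A_{<N}^n.$$
By (13), every translate $V+\lambda$ with $\lambda\in A_{<N}^n$ is a component of $\{R_N=0\}$. There are at most $q^N\deg R$ components. Hence
$$\#\Lambda_N\gg q^{(n-1)N}. \tag{14}$$

*The stabilizer lies near a hyperplane.* Let $P$ be an irreducible equation of $V$. Comparing top-degree parts shows that $P(Z+\lambda)=P(Z)$ for $\lambda\in\Lambda$.

Write $P(Z+U)=\sum_\mu c_\mu(U)Z^\mu$. Choose $\mu$ of maximal total degree with $c_\mu$ nonconstant; this is possible because $c_0=P$. Take the coefficient of $Z^\mu$ in
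$$P(Z+U+U')=\sum_{\mu'}c_{\mu'}(U)(Z+U')^{\mu'}.$$
It shows that $c_\mu(U+U')-c_\mu(U)$ does not depend on $U$. Thus $c_\mu-c_\mu(0)$ is a nonzero additive polynomial, and it vanishes on $\Lambda$.

Its top-degree part is $\varphi^{p^j}$ for a nonzero linear form $\varphi$. Its other terms have degree at most $p^{j-1}$. Consequently
$$|\varphi(\lambda)|\ll\|\lambda\|^{1/p}\qquad(\lambda\in\Lambda).$$

*The variety $V$ is a hyperplane.* For a suitable constant $C$, both $\Lambda_N$ and $\theta\Lambda_N$ are subgroups of
$$\{\lambda\in A_{<N+1}^n:|\varphi(\lambda)|\le Cq^{N/p}\}.$$
This group has $O(q^{(n-1+1/p)N})$ elements. To see this, fix all coordinates except one that occurs in $\varphi$. By (14),
$$\#(\Lambda_N\cap\theta\Lambda_N)\gg q^{(n-1-1/p)N}.$$

An algebraic set of dimension at most $n-2$ has only $O(q^{(n-2)N})$ points in the grid $A_{<N}^n$. For any $z\in V$, the set $(V-z)\cap\theta(V-z)$ contains $\Lambda\cap\theta\Lambda$, so it has dimension $n-1$. By irreducibility, $V-z=\theta(V-z)$.

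Since $\theta$ has infinite multiplicative order, $V-z$ is a cone. Thus $V$ contains the line through any two of its points, and so it is an affine hyperplane. By (14) and the grid bound, $\Lambda$ spans its direction. After renumbering,
$$V=\Big\{\sum a_iZ_i=\sum a_i\xi_i\Big\},\qquad a_i\in k,\quad a_1=1.$$

*Contradiction.* The set $\{\beta_r:r\in k\}\subset F$ is infinite. So we can choose $r_2,\dots,r_n\in k$ with $R(Y_1,\beta_{r_2},\dots,\beta_{r_n})\ne0$. Put
$$z=\sum_ia_i\xi_i-\sum_{i\ge2}a_ir_i\in\bar k\setminus k.$$
The point $(z,r_2,\dots,r_n)$ lies on $V$, so it is a zero of $R_N$ for every $N\ge N_0$. Hence $R(\beta_z,\beta_{r_2},\dots,\beta_{r_n})=0$. This contradicts Lemma 3.1. ∎

## 5. Independence of the infinite products

Let $X$ be reduced, and let $\xi_1,\dots,\xi_n$ be as in Proposition 4.1. Assume that each $x\in X$ has the form
$$x=t_x(\xi),\qquad t_x(Z)=r_x+\sum_ia_{x,i}Z_i,\qquad r_x\in k,\quad a_{x,i}\in A. \tag{15}$$
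By Proposition 4.1 we may identify $\mathcal F=F(\beta_{\xi_1},\dots,\beta_{\xi_n})$ with $F(Y)$. This identification is compatible with $\sigma$.

Fix a positive multiple $e$ of $\ell$ that is at least every $\deg a_{x,i}$. By (12) and Lemma 3.1, for $m\ge e$ the coordinates of $\sigma^m\beta_{x+\delta}$ lie in $\mathcal F$, and
$$(\sigma^m\beta_{x+\delta})_N=b_{N+m}(t_x(Z)+\delta). \tag{16}$$

Let $\mathbb J$ be the algebraic group over $\mathbf C$ with $\mathbb J(K)=(K[\delta]/(\delta^J))^\times$. It is the product of the scalars $\mathbb G_m$ and a connected unipotent group. Let $I$ be the set of triples $(x,\epsilon,c)$ with $x\in X$ and $(\epsilon,c)\ne(1,0)$. Put $\mathbb G=\mathbb J^I$.

Define $\mathcal G\in\mathbb G(\mathcal M)$ by
$$\mathcal G_{x,\epsilon,c}=\prod_{m\ge e,\ m\equiv c\ (\ell)}(1+\epsilon\,\sigma^m\beta_{x+\delta}).$$
The quotient $g=\mathcal G/\sigma^\ell\mathcal G$ has components $1+\epsilon\sigma^{e+c}\beta_{x+\delta}$, so it lies in $\mathbb G(\mathcal F)$.

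**Proposition 5.1.** *The $J\cdot\#I$ coordinates of $\mathcal G$ are algebraically independent over $\mathcal F$.*

*Proof.* Suppose not.

**Step 1. There is a nontrivial homomorphism $\chi:\mathbb G\to\mathbb H$ over $\mathbf C$, with $\mathbb H=\mathbb G_m$ or $\mathbb G_a$, such that $\chi(\mathcal G)\in\mathbb H(\mathcal F)$.**

A nonzero relation lies in $\mathcal F\otimes M$ for some finite-dimensional translation-stable subspace $M\subset\mathbf C[\mathbb G]$. By the Lie–Kolchin theorem, $M$ has a basis $u_1,u_2,\dots$ in which translations are triangular. Let $\alpha_1,\alpha_2,\dots$ be the diagonal characters.

Choose $P=u_j+\sum_{i<j}p_iu_i$, with $p_i\in\mathcal F$ and $P(\mathcal G)=0$, such that $j$ is minimal. Let $P^\tau$ be obtained by applying $\tau=\sigma^\ell$ to the coefficients, and let $U$ denote a variable point of $\mathbb G$. Then $\alpha_j(g)P^\tau(g^{-1}U)$ is a relation of the same form. By minimality it equals $P(U)$.

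It follows that
$$P^*(U)=\alpha_j(\mathcal G)^{-1}P(\mathcal GU)\in\mathcal M\otimes M$$
is fixed by $\tau$. Hence $P^*\in M$. We have $P^*\neq0$ and $P^*(1)=0$, so the line $\mathbf CP^*$ is not stable under all translations.

Let $\mathbb S$ be the scheme-theoretic stabilizer of this line. The orbit map
$$\mathbb G/\mathbb S\to\mathbb P(M),\qquad \gamma\mapsto[P^*(\gamma^{-1}U)],$$
is an immersion [Mi, Ch. 7]. It sends $\mathcal G$ to the $\mathcal F$-rational point $[P]$. So the image of $\mathcal G$ in $\mathbb G/\mathbb S$ is $\mathcal F$-rational.

The group $\mathbb G/\mathbb S$ is nontrivial, smooth, connected, commutative and affine. It therefore has $\mathbb G_m$ or $\mathbb G_a$ as a quotient. This gives $\chi$.

**Step 2. Every such $\chi$ is trivial.**

Write $\mathbb H$ multiplicatively in both cases. Let $\chi_{x,\epsilon,c}:\mathbb J\to\mathbb H$ be the components of $\chi$, and put $\chi_{x,1,0}=1$. Say that $0\neq a\in A$ has *type* $(\epsilon,c)$ if $\epsilon a$ is monic and $\deg a\equiv c \pmod \ell$. In that case put $\chi_{x,a}=\chi_{x,\epsilon,c}$.

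Put $h=\chi(\mathcal G)$, so that $h/\sigma^\ell h=\chi(g)$. Fix a large multiple $N_0$ of $\ell$. Specialize this identity at $N_0,N_0+\ell,\dots$ and multiply the results. By (8), (13) and (16), for every multiple $N>N_0$ of $\ell$,
$$\frac{h_{N_0}(Z)}{h_N(Z)}=\prod_{x\in X}\ \prod_{\substack{a\in A\\ N_0+e\le\deg a<N+e}}\chi_{x,a}\Big(\frac{t_x(Z)+a+\delta}{a}\Big). \tag{17}$$

The hyperplanes $H_{x,a}=\{t_x(Z)+a=0\}$, for $(x,a)\in X\times A$, are pairwise distinct. Indeed, a coincidence gives $x'+a'=\rho(x+a)$ with $\rho\in k$. Since $X$ is reduced, this forces $x=x'$, and then $a=a'$.

Call an element of $\mathbb H(\mathbf C(Z))$ *regular along* a hyperplane $H$ if it lies in $\mathbb H(\mathcal O_H)$, where $\mathcal O_H$ is the local ring at the generic point of $H$. The factor indexed by $(x,a)$ in (17) is regular along every hyperplane other than $H_{x,a}$. The fixed function $h_{N_0}$ is regular along all but finitely many hyperplanes. Hence, whenever $\deg a$ is large enough and $N>\deg a$,
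$$h_N(Z)\cdot\chi_{x,a}(t_x(Z)+a+\delta)\quad\text{is regular along }H_{x,a}. \tag{18}$$

Fix $(x,\epsilon,c)\in I$ and an index $i$ with $a_{x,i}\ne0$. Choose multiples $a,a'$ of $a_{x,i}$, both of large degree, of types $(\epsilon,c)$ and $(1,0)$ respectively. Then $H_{x,a'}=H_{x,a}+\lambda$ for some $\lambda\in A^n$.

Take $N$ large. Since $\chi_{x,a'}=1$, (18) shows that $h_N$ is regular along $H_{x,a'}$. By (13), $h_N$ is invariant under translation by $\lambda$, so it is also regular along $H_{x,a}$. Applying (18) to $a$, we find that the one-variable function
$$t\longmapsto\chi_{x,\epsilon,c}(t+\delta)$$
is regular at $t=0$ as a map to $\mathbb H$.

If $\mathbb H=\mathbb G_m$, then $\chi_{x,\epsilon,c}$ is the $m$-th power of the constant coefficient, for some $m\in\mathbb Z$. The function is $t^m$, so $m=0$.

If $\mathbb H=\mathbb G_a$, then $\chi_{x,\epsilon,c}$ is trivial on scalars. The function equals $\chi_{x,\epsilon,c}(1+\delta/t)$, which is a polynomial in $1/t$ without constant term. So it vanishes. The scalars and the elements $1+u\delta$ generate $\mathbb J(\mathbf C)$, because polynomials over $\mathbf C$ split. Hence $\chi_{x,\epsilon,c}$ is again trivial.

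So $\chi$ is trivial, which contradicts Step 1. ∎

## 6. Proof of Theorem A

We may enlarge the list $\xi_1,\dots,\xi_n$ so that $X\subset k+\sum k\xi_i$. We may also divide the $\xi_i$ by a common nonzero element of $A$, since by (C) this does not change the algebraic closure of $k(E(\xi_i))$. So we may assume (15).

A relation over $\mathcal W$ involves only finitely many derivatives, and its coefficients are algebraic over finitely many of the generators of $\mathcal W$. Choose $J$, a multiple $L$ of $\ell$, and a finite set $X_0\subset k\setminus(-A_+\cup\{0\})$ so that the following hold. All derivatives involved have order less than $J$. All the generators involved have $r\in X_0$ and $y\in\frac1{q^L-1}\mathbb Z$. Use this $J$ and $L$ in Sections 3–5.

For $N=0,L,2L,\dots$ consider two lists of coordinates.

**List 1.** For $r\in X_0$ and $c\in\mathbb Z/L$:
$$\theta,\qquad \prod_{\substack{0\le m<N\\ m\equiv c\ (L)}}(1+\theta v_m^{q-1}),\qquad w_N(r+\delta),\qquad \prod_{\substack{0\le m<N\\ m\equiv c\ (L)}}\big(1+b_m(r+\delta)\big).$$

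**List 2.** For $1\le i\le n$ and $(x,\epsilon,c)\in I$:
$$w_N(\xi_i),\qquad w_N(x+\delta),\qquad \prod_{\substack{0\le m<N+e\\ m\equiv c\ (\ell)}}\big(1+\epsilon\, b_m(x+\delta)\big).$$

*Theorem B applies.* Recall that $b_m=v_mw_m$. By (10), the passage from $N$ to $N+L$ is a map of the form (4), with
$$Q=q^L,\qquad \Delta=\prod_{0\le j<L+e}\big(1+\theta v^{(q-1)q^j}\big).$$
This holds both for List 1 alone and for the two lists together.

All coordinates lie in $K=\mathbb F(\theta,v_0,\xi_1,\dots,\xi_n)$. By (8), each entry is a product of $O(q^N)$ factors of degree at most one in $\delta$, each with coefficients of height $O(N)$, and one scalar of height $O(q^N)$. So all coordinates have height $O(Nq^N)$. Thus Theorem B applies to both systems.

*The limits.* Let $\omega'$ be the limit of List 1, and let $\omega$ be the limit of both lists together.

The vector $\omega'$ consists of $\theta$ and of the quantities $U_c$, $E(r+\delta)$ and $G_c(r+\delta)$, formed with period $L$. By (3) and (D), $\tilde\pi$ and the chosen generators of $\mathcal W$ are algebraic over $\mathbb F(\omega')$.

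The limits of List 2 are $E(\xi_i)$, $E(x+\delta)$ and $G_c(\epsilon x+\epsilon\delta)$, the last formed with period $\ell$.

*The interpolating series.* The series given by Lemma 2.1 for List 1 all lie in $F$. For $w_N(r+\delta)$ this is Lemma 3.1. For each product, the series $f$ satisfies $\sigma^Lf=uf$ with $u\in\mathbb J(F)$. So its coordinates lie in $F$, by induction on the power of $\delta$.

The series for List 2 include
$$\beta_{\xi_i}/v\qquad\text{and}\qquad G_c(\epsilon x+\epsilon\delta)\cdot\mathcal G_{x,\epsilon,c}^{-1}.$$
Here $G_c(\epsilon x+\epsilon\delta)\in\mathbb J(\mathbf C)$, because $x\notin A$. By Propositions 4.1 and 5.1, these series give $n+J\cdot\#I$ coordinates that are algebraically independent over $F$.

*Conclusion.* Apply Theorem B to both systems and subtract. This gives
$$\operatorname{trdeg}_{\mathbb F(\omega')}\mathbb F(\omega)\ge n+J\cdot\#I.$$

By (C), the coordinates of $E(x+\delta)=E(x)+E(\delta)$ are algebraic over $k(\tilde\pi,E(\xi_1),\dots,E(\xi_n))$. Therefore the remaining $n+J\cdot\#I$ numbers are algebraically independent over $\mathbb F(\omega')$. These numbers are the $E(\xi_i)$ and the coordinates of the $G_c(\epsilon x+\epsilon\delta)$.

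By (2), the coordinates of $G_c(\epsilon x+\epsilon\delta)$ and the numbers $\partial^j\Gamma(\epsilon x,y_c)$, for $j<J$, generate the same field over the algebraic closure of $\mathbb F(\omega')$. So the relation we started with is trivial. ∎
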